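\documentclass[11pt,reqno]{amsart}
\usepackage{geometry, amssymb, mathtools, enumitem, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title[Irrotational Edge Waves]{Irrotational Edge Waves of Small and Large Amplitude on a Sloping Beach in the Presence of Surface Tension}
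\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three-dimensional irrotational Euler equations with gravity and surface tension have edge wave solutions on a plane beach. These waves travel along the coast, move the shoreline, and decay exponentially offshore. Small-amplitude waves exist for every slope and every acute contact angle. On gentle slopes, and for every contact angle, we also construct waves of large amplitude: each nondegenerate two-dimensional periodic capillary-gravity wave on deep water is a limit of rescaled shorelines of three-dimensional edge waves. In particular, there are edge waves whose shoreline is not a graph over the coast.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Steady edge waves}
Consider a plane beach inclined at an angle $\beta\in(0,\pi/2)$ to the horizontal. We choose Cartesian coordinates $(x,y,z)$ in which the beach is $\{z=0\}$, the $x$-axis runs along the coast, and the $y$-axis points up the slope. The height of a point is then
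\[
 V:=y\sin\beta+z\cos\beta .
\]
The water occupies a domain $\Omega\subset\{z>0\}$ bounded by part of the beach and by a free surface $\Sigma$. These meet along the \emph{shoreline} $\partial\Sigma$, which is also unknown. We write $N$ for the outward unit normal and $H$ for the sum of the principal curvatures of $\Sigma$, taken positive for a ball. Units are chosen so that the density, the gravitational acceleration, and the coefficient of surface tension all equal $1$. This is possible whenever the three are positive.

Suppose that the flow is irrotational and is steady in a frame moving along the coast with speed $c>0$. Writing the velocity in that frame as $-c\nabla\Phi$, the Euler equations become
\begin{equation}\label{main}
\begin{dcases}
 \Delta\Phi=0 & \text{in }\Omega,\\
 \partial_N\Phi=0 & \text{on }\partial\Omega,\\
 \frac{c^2}{2}\big(|\nabla\Phi|^2-1\big)+V+H=h & \text{on }\Sigma,\\
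 N\cdot e_3=\cos\theta & \text{on }\partial\Sigma .
\end{dcases}
\end{equation}
The last line is Young's law for the normal of $\Sigma$, with a given contact angle $\theta\in(0,\pi)$. The constant $h$ is the sea level. It can be changed by a translation in $y$, and we fix
\[
 h:=2\sin\frac{\theta-\beta}{2}.
\]
For every $c$ there is a \emph{state of rest}, in which $\Phi=x$ and $\Sigma$ is a static meniscus. The meniscus is flat when $\theta=\beta$.

\begin{definition}
An \emph{edge wave} of wavenumber $k$ is a solution of \eqref{main} such that
\begin{enumerate}[label=\alph*)]
\item for some $\alpha>0$, the surface $\Sigma$ is embedded and $C^{2,\alpha}$ up to the shoreline, and $\Phi$ is $C^{1,\alpha}$ in $\overline\Omega$;
\item $\Omega$ and $\Phi-x$ are $2\pi/k$-periodic in $x$, and $\Omega$ is not independent of $x$;
\item $\nabla\Phi-e_1$ and $V|_\Sigma-h$ tend to zero exponentially as $y\to-\infty$.
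\end{enumerate}
\end{definition}

All of our waves will be symmetric under $x\mapsto-x$. In the first theorem, $r$ is the arclength along the meniscus measured from the shore, and $c_*(k)$ is the speed of the slowest linear mode, defined in \eqref{rayleigh}.

\begin{thm}[Small-amplitude edge waves]\label{thm small}
Let $\beta,\theta\in(0,\pi/2)$. There are $k_0>0$ and a set $\mathcal D$ with no accumulation point in $(k_0,\infty)$ such that the following hold.
\begin{enumerate}[label=\alph*)]
\item For each $k\in(k_0,\infty)\setminus\mathcal D$, a $C^1$ curve of edge waves of wavenumber $k$ bifurcates from the state of rest at $c=c_*(k)$. The displacement of the surface is $a\,\xi_k(r)\cos kx+O(a^2)$, where $a$ is the parameter on the curve and $\xi_k>0$.
\item If $\theta=\beta$, one can take $k_0=\sin\beta$, and
\begin{equation}\label{stokes}
 (1+k^2)\sin\beta\le k\,c_*(k)^2\le(1+2k^2)\sin\beta .
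\end{equation}
\end{enumerate}
\end{thm}

On a gentle beach, part b) includes waves much longer than the capillary length. For these, \eqref{stokes} agrees with Stokes's dispersion relation $kc^2=\sin\beta$ up to a relative error $2k^2$.

\subsection{Waves of large amplitude}
Our main result concerns the limit $\beta\to0$ with $\theta$ fixed. In this limit the shoreline, seen from above, solves a two-dimensional water wave problem, which we now recall.

Let $\Gamma$ be a smooth embedded curve in the $(X,Y)$-plane that is $2\pi$-periodic in $X$ and symmetric under $X\mapsto-X$. It need not be a graph. Let $D$ be the region below it, $n$ the outward normal, and $\kappa$ the curvature, taken positive where $D$ is convex. Let $\phi$ be the harmonic function in $D$ for which $\partial_n\phi=0$ on $\Gamma$ and $\phi-X$ is bounded, periodic, and odd in $X$. We call $\Gamma$ a \emph{planar wave} with parameters $G\ge0$ and $\lambda>0$ if
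\begin{equation}\label{planar}
 \frac\lambda2\big(|\nabla\phi|^2-1\big)+GY+\kappa=0\qquad\text{on }\Gamma .
\end{equation}
This is the classical problem of periodic capillary-gravity waves on deep water.

Let $\gamma(S)$ parametrize $\Gamma$ by arclength, starting on the axis of symmetry, and let $L$ be the length of one period. For a small, even, $L$-periodic function $f$, put $\gamma_f:=\gamma+fn$. We use the subscript $f$ for all objects attached to this curve. Let $\cE(f)$ be the left side of \eqref{planar} for $\gamma_f$, viewed as a function of $S$. A planar wave is \emph{nondegenerate} if $\cE'(0)$ is injective on smooth, even, $L$-periodic functions. Finally, set
\begin{equation}\label{ell}
 h_0:=2\sin\frac\theta2,\qquad \ell:=\frac{4}{3h_0}\Big(1-\cos^3\frac\theta2\Big).
\end{equation}

\begin{thm}[Large-amplitude edge waves]\label{thm large}
Let $\theta\in(0,\pi)$, and let $\Gamma$ be a non-flat, nondegenerate planar wave with parameters $G>0$ and $\lambda>0$. For every sufficiently small $\eps>0$, the beach with
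\begin{equation}\label{scaling}
 \sin\beta=\ell G\eps^2\quad\text{carries an edge wave with}\quad k=\eps,\quad c^2=\ell\lambda\eps .
\end{equation}
As $\eps\to0$,
\begin{enumerate}[label=\alph*)]
\item the rescaled shoreline $\eps\,\partial\Sigma$ converges to $\Gamma$ in $C^1$;
\item $\nabla\Phi(x,y,z)-(\nabla\phi(\eps x,\eps y),0)\to0$ uniformly in $\Omega$, where $\phi$ is extended smoothly across $\Gamma$;
\item the depth at $\eps^{-1}(X,Y)$ tends to $h_0$, locally uniformly for $(X,Y)\in D$.
\end{enumerate}
\end{thm}

No smallness is assumed of $\Gamma$. The excursion of the shoreline is comparable to the wavelength, and the fluid velocity is comparable to the wave speed.

To exhibit specific shapes, recall Crapper's solutions \cite{Crapper} of \eqref{planar} with $G=0$. They are the images $\Gamma_a$ of the real axis under
\begin{equation}\label{crapper}
 W_a(\xi):=\xi+\frac{4i}{1+ae^{-i\xi}},\qquad\text{with}\quad\lambda=\frac{1-a^2}{1+a^2}.
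\end{equation}
The curve $\Gamma_a$ is embedded for $0<a<a_*\approx0.4547$, and it overhangs when $a>\sqrt2-1$.

\begin{cor}[Overhanging shorelines]\label{cor}
Let $\theta\in(0,\pi)$, $a\in(0,a_*)$, and $\eta>0$. Every sufficiently gentle beach carries an edge wave whose shoreline, after a dilation and a translation, is within $\eta$ of $\Gamma_a$ in $C^1$. In particular, it carries edge waves whose shoreline is not a graph over the $x$-axis.
\end{cor}

\begin{remark}
Surface tension is essential to our proofs, and we do not settle the problem for pure gravity waves. In that case short deep-water waves are arbitrarily slow, so all high harmonics of an edge wave are able to propagate out to sea.
\end{remark}

\subsection{History of the problem}
Edge waves were discovered by Stokes \cite{Stokes} in 1846 as solutions of the linearized equations, and Ursell \cite{Ursell} found the higher modes. Whitham \cite{Whitham} computed nonlinear corrections to Stokes's wave by a formal expansion in the amplitude; see also Minzoni \cite{Minzoni}, Yeh \cite{Yeh}, and Johnson \cite{Johnson}. Ehrnstr\"om, Escher, and Matioc \cite{EEM} proved existence results for a two-dimensional asymptotic model.

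For the full Euler equations, Yih \cite{Yih} observed that Gerstner's wave can be adapted to a plane beach, and Constantin \cite{Constantin} gave the resulting gravity edge wave in explicit and rigorous form. Variants with stratification or a current appear in \cite{Stuhlmeier,Hsu}. All of these exact solutions are rotational. As far as we know, Theorems \ref{thm small} and \ref{thm large} are the first existence results for nonlinear irrotational edge waves of the full equations, with or without surface tension.

Linear edge waves with surface tension were studied by Muzylev, Bulgakov, and Duran-Matute \cite{MBD}. Linear waves carried by the contact line of an inviscid liquid were predicted by Brochard-Wyart \cite{BW} and observed in superfluid helium \cite{PGR}. Noblin, Buguin, and Brochard-Wyart \cite{NBB} described such waves on the rim of a puddle using an effective line tension. That tension is the product $h_0\ell$ in \eqref{ell}.

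Without a shore, the theory of three-dimensional capillary-gravity waves is well developed; see the survey \cite{survey}. We mention the doubly periodic waves of Reeder and Shinbrot \cite{RS} and Craig and Nicholls \cite{CN}, the waves with more general transverse profiles of Groves \cite{Groves}, and the recent global branches of Hilder, To, and Wahl\'en \cite{HTW}. In two dimensions, the nondegeneracy of Crapper's waves is due to Okamoto and Sh\=oji \cite{OS}. Their continuation to small $G$ is due to Akers, Ambrose, and Wright \cite{AAW} and de Boeck \cite{deBoeck}.

\subsection{Plan of the article}
Throughout, we read Bernoulli's condition as an elliptic equation on $\Sigma$ in which the flow is a lower-order forcing. This way of treating second-order boundary conditions is found in Luo and Trudinger \cite{LT} and, for two-phase problems, in Le \cite{Le}. Section \ref{sec elliptic} supplies the estimates for the flow. They hold up to the shoreline, and they remain useful as the period tends to infinity. Theorem \ref{thm small} is proved in Section \ref{sec small} by bifurcation from a simple eigenvalue.

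In Section \ref{sec large} we bend the meniscus along a large dilation of $\Gamma$ and correct it by a fixed point argument. Del Pino, Pacard, and Wei \cite{dPPW} used a one-dimensional profile in this way for Serrin's overdetermined problem. The additional difficulty here is the three-dimensional potential flow. A direct energy estimate bounds its deviation from the planar flow only by $O(1)$. We gain a small power of $\eps$ by Widman's hole-filling argument \cite{Widman}, and we arrange the fixed point problem so that any positive power suffices.

\section{Elliptic theory}\label{sec elliptic}

\subsection{The state of rest}
In this subsection we also allow $\beta=0$. Define $\vartheta(r)$ for $r\ge0$ by
\[
 \tan\frac{\vartheta-\beta}{4}=e^{-r}\tan\frac{\theta-\beta}{4},
\]
so that $\vartheta(0)=\theta$, $\vartheta'(0)=-h$, and $\vartheta''=\sin(\vartheta-\beta)$. In the plane of points $\bp=(t,z)$, let
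\[
 \mm(r)=(t(r),z(r)):=\int_0^r(\cos\vartheta,\sin\vartheta)\dd r' .
\]
Let $\omega$ be the region between this curve and the positive $t$-axis. It is mapped into itself by translations in the positive $t$-direction, and it is convex if $\theta\ge\beta$. The outward normal along the curve is $(-\sin\vartheta,\cos\vartheta)$, the curvature is $-\vartheta'$, and
\begin{equation}\label{rest}
 z(r)\cos\beta-t(r)\sin\beta-\vartheta'(r)=h .
\end{equation}
With $y=-t$, this is the state of rest.

Let $\TT$ be a circle with coordinate $s$. We put $\cC:=\TT\times\omega$ and identify its upper face with $\cS:=\TT\times[0,\infty)$. The words even and odd refer to $s$. For functions on $\cC$ or $\cS$, the space $C^{j,\alpha}_\nu$ is defined by the norm
\[
 \|u\|_{j,\nu}:=\sup_{(s,\bp)}e^{\nu|\bp|}\,\|u\|_{C^{j,\alpha}(B_1(s,\bp))} .
\]
Balls are always intersected with the domain of the function. On $\cS$ we have $|\bp|=r+O(1)$.

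Choose a compactly supported cutoff $\chi_0(r)$ equal to $1$ near $r=0$ and near the set $\{\vartheta\ge\pi/2\}$, and let
\[
 \bv(r):=\Big(-\frac{\chi_0}{\sin\vartheta},\ \frac{1-\chi_0}{\cos\vartheta}\Big).
\]
This field has normal component $1$, and it is tangent to the beach at $r=0$. The formula $\bp=\mm(r)+\varrho\,\bv(r)$, with $-\varrho_0<\varrho\le0$, gives coordinates on a collar in $\overline\omega$. Fix a cutoff $\chi(\varrho)$ that equals $1$ near $0$ and vanishes near $-\varrho_0$. For a small function $w$ on $\cS$, define
\[
 \Theta_w(s,\bp):=\big(s,\ \bp+\chi(\varrho)w(s,r)\bv(r)\big)
\]
on the collar, and extend by the identity. This diffeomorphism displaces the surface by $w\bv$ and slides the lower face along the beach.

Since $V+H$ is constant at rest, the tangential part of $\bv$ does not affect its first variation. The first variation of the contact angle is $w_r+\vartheta'w\,\bv\cdot\mm'$ at $r=0$. Hence the first variations of $V+H$, and of $\theta$ minus the contact angle, are $-w_{ss}+Jw$ and $Bw$, where
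\begin{equation}\label{JB}
 J:=-\partial_r^2+q,\qquad q:=\cos(\vartheta-\beta)-\vartheta'^2,\qquad Bw:=-(w_r+h\cot\theta\,w)|_{r=0}.
\end{equation}
We regard $J$ as a self-adjoint operator with boundary condition $B\xi=0$. A direct calculation gives $J\sin\vartheta=\sin\beta$ and $B\sin\vartheta=0$. Therefore its quadratic form satisfies
\begin{equation}\label{Q}
\begin{aligned}
 Q(\xi)&:=\int_0^\infty(\xi'^2+q\xi^2)\dd r-h\cot\theta\,\xi(0)^2\\
 &\phantom{:}=\int_0^\infty\Big[\sin^2\vartheta\,\Big|\Big(\frac{\xi}{\sin\vartheta}\Big)'\Big|^2+\frac{\sin\beta}{\sin\vartheta}\,\xi^2\Big]\dd r .
\end{aligned}
\end{equation}
In particular, $Q$ is coercive on $H^1(0,\infty)$ when $\beta>0$.

A subscript $0$ on $\vartheta,q,B,Q$ refers to $\beta=0$. For fixed $\theta$, we have $\vartheta-\vartheta_0=O(\beta)$ uniformly in $r$, together with all derivatives. Thus $\chi_0$, $\varrho_0$, and the constants in the next subsection can be chosen uniformly as $\beta\to0$.

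\subsection{Estimates for the velocity potential}
We study the conormal problem
\begin{equation}\label{conormal}
 \int_\cC A\nabla u\cdot\nabla\zeta=\int_\cC F\cdot\nabla\zeta ,
\end{equation}
where the test functions $\zeta$ need not vanish on $\partial\cC$. Let $0<\alpha<1/2$. We assume that the matrix $A$ is symmetric, uniformly elliptic, and bounded in $C^\alpha$. We also assume that the angle of $\cC$ along its edge, measured in the metric $A^{-1}$, is at most $\pi/(1+2\alpha)$.

\begin{lemma}[regularity at the shoreline]\label{lem edge}
If $u\in H^1(B_2)$ satisfies \eqref{conormal} for all $\zeta$ supported in a ball $B_2$ centered in $\overline\cC$, then
\[
 \|\nabla u\|_{C^\alpha(B_1)}\le CM,\qquad M:=\|\nabla u\|_{L^2(B_2)}+\|F\|_{C^\alpha(B_2)} .
\]
The same holds for any other pair of concentric balls.
\end{lemma}

\begin{proof}
Away from the edge this is the usual Schauder estimate. At the edge we use Campanato's method. Straighten $\cC$ to a wedge and fix a point $0$ on its edge. After a linear change of variables, $A(0)=I$ and the opening is $\theta'\le\pi/(1+2\alpha)$. After subtracting a linear function from $u$, we also have $F(0)=0$.

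By separation of variables, the homogeneous harmonic functions on the wedge with zero Neumann data have degrees $m\pi/\theta'+j$, with integers $m,j\ge0$. The only ones of degree less than $1+2\alpha$ are the multiples of $1$ and of the coordinate $s$ along the edge. Gradients of functions of different degrees are orthogonal on each ball $B_R(0)$.

Let $E(R)$ be the minimum over $b\in\R$ of the root mean square of $\nabla u-be_1$ on $B_R(0)$, attained at $b_R$. Let $v$ be the harmonic function in $B_R(0)$ with zero Neumann data on the faces and $v=u$ on the sphere. By the energy estimate, the root mean square of $\nabla(u-v)$ is at most $CR^\alpha(E(R)+|b_R|+M)$. Expanding $v$ in homogeneous functions, we find
\[
 E(R/2)\le2^{-2\alpha}E(R)+CR^\alpha\big(E(R)+|b_R|+M\big),\qquad|b_{R/2}-b_R|\le CE(R).
\]
Iteration gives $|b_R|\le CM$ and $E(R)\le CMR^\alpha$. Now apply the interior and flat boundary Schauder estimates to $u-b_Rs$ on balls in $B_R(0)$ whose radius and distance to the edge are comparable to $R$. On each such ball, $\nabla u$ has $C^\alpha$ seminorm at most $CM$ and differs from $b_Re_1$ by at most $CMR^\alpha$. Since the edge point was arbitrary, the lemma follows.
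\end{proof}

From now on, $A$ is invariant under the reflection $s\mapsto-s$, and $F$ has the symmetry of the gradient of an odd function.

\begin{lemma}[long periods]\label{lem flow}
Let $\TT$ have length $L/\eps$, where $0<\eps\le1$, and let $F$ be supported within a fixed distance of $\cS$. There are $\mu_0,\delta\in(0,1/2]$, depending only on $L$ and the ellipticity constants of $A$, with the following property. If $0<\mu\le\mu_0$ and $F\in C^{0,\alpha}_{\mu\eps}$, then \eqref{conormal} has a unique odd solution $u\in H^1(\cC)$, and
\[
 \|\nabla u\|_{0,\mu\eps}\le C\eps^{-1}\|F\|_{0,\mu\eps}.
\]
If $\theta\ge\beta$, then in fact
\begin{equation}\label{gain}
 \|\nabla u\|_{0,\mu\eps}\le C\eps^{\delta-1}\|F\|_{0,\mu\eps}.
\end{equation}
\end{lemma}

\begin{proof}
Odd functions satisfy $\|u\|_{L^2(\TT)}\le C\eps^{-1}\|u_s\|_{L^2(\TT)}$. Existence and uniqueness therefore follow from the Lax--Milgram theorem, since both sides of \eqref{conormal} vanish for even $\zeta$.

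Fix $(s_0,\bp_0)\in\overline\cC$ and put $M:=e^{-\mu\eps|\bp_0|}\|F\|_{0,\mu\eps}$. Test with $e^{2\varphi}u$, where $\varphi:=-2\mu_0\eps|\bp-\bp_0|$. For small $\mu_0$, the inequality above absorbs the terms containing $\nabla\varphi$. By the assumption on the support of $F$,
\begin{equation}\label{energy}
 \int_\cC e^{2\varphi}|\nabla u|^2\le C\int_\cC e^{2\varphi}|F|^2\le C\eps^{-2}M^2 .
\end{equation}
Together with Lemma \ref{lem edge}, this proves the first estimate.

Now let $\theta\ge\beta$, so that $\omega$ is convex, and regard $u$ as a periodic function on $\R\times\omega$. Set
\[
 \omega_R:=\omega\cap B_R(\bp_0),\qquad U_R:=(s_0-R,s_0+R)\times\omega_R,\qquad I(R):=\int_{U_R}|\nabla u|^2 .
\]
We claim that, with an absolute constant $C$,
\begin{equation}\label{poincare}
 \inf_{m\in\R}\int_{U_{2R}\setminus U_R}|u-m|^2\le CR^2\big(I(2R)-I(R)\big).
\end{equation}
The set $U_{2R}\setminus U_R$ is the union of the two convex blocks $U^\pm:=U_{2R}\cap\{\pm(s-s_0)\ge R\}$ and the tube
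\[
 U^0:=(s_0-2R,s_0+2R)\times(\omega_{2R}\setminus\omega_R).
\]
Let $m_\pm$ be the mean of $u$ on $U^\pm$. The Poincar\'e inequality for convex sets bounds $\int_{U^\pm}|u-m_\pm|^2$ by the right side of \eqref{poincare}. Integration along lines in the $s$-direction then gives the same bound for $\int_{U^0}|u-m_\pm|^2$, and hence for $|U^0|\,|m_+-m_-|^2$. The translate of $\omega_{R/2}$ by $3R/2$ in the $t$-direction lies in $\omega_{2R}\setminus\omega_R$, and $|\omega_{R/2}|\ge|\omega_{2R}|/16$ by convexity. Thus $|U^0|\ge|U_{2R}|/16$, and the claim follows.

Next test \eqref{conormal} with $\eta^2(u-m)$, where $\eta$ is a cutoff equal to $1$ on $U_R$ and supported in $U_{2R}$. For $1\le R\le1/\eps$ we have $\int_{U_{2R}}|F|^2\le CR^2M^2$, so \eqref{poincare} gives
\[
 I(R)\le C_1\big(I(2R)-I(R)\big)+CR^2M^2 .
\]
Here $C_1$ depends only on the ellipticity. Choose $\delta\le1/2$ with $C_1/(C_1+1)\le4^{-\delta}$. Then
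\[
 I(R)\le4^{-\delta}I(2R)+CR^2M^2 .
\]
Iterating from $R=2$ up to $R\approx1/\eps$ and using \eqref{energy}, we obtain $I(2)\le C\eps^{2\delta-2}M^2$. Lemma \ref{lem edge} now yields \eqref{gain}.
\end{proof}

\subsection{Exponential weights}
For the equations on the surface we use the conjugation argument of Combes and Thomas \cite{CT}.

\begin{lemma}[conjugation]\label{lem CT}
Let $\mathfrak a$ be a bilinear form that induces an isomorphism from a Hilbert space of functions $\mathcal H$ onto its dual, with inverse of norm at most $M$. Suppose that multiplication by $e^{\pm\varphi}$ is bounded on $\mathcal H$ and that
\[
 |\mathfrak a(e^{-\varphi}u,e^\varphi v)-\mathfrak a(u,v)|\le(2M)^{-1}\|u\|\,\|v\|\qquad\text{for all }u,v\in\mathcal H .
\]
Then $\mathfrak a(u,\cdot)=F$ implies $\|e^\varphi u\|\le2M\|F(e^\varphi\,\cdot)\|_{\mathcal H^*}$.
\end{lemma}

\begin{proof}
The conjugated form is invertible by a Neumann series, and it sends $e^\varphi u$ to $F(e^\varphi\,\cdot)$.
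\end{proof}

We will apply this in $H^1$ spaces with $\varphi=-\nu_0\min(\mathrm{dist},m)$, and then let $m\to\infty$. Here $\nu_0$ is small and dist is the distance to a point, or to a circle $\TT\times\{\bp_0\}$ if the period is fixed. The conclusion is as follows. If the data are bounded by $e^{-\nu|\bp|}$, where $0<\nu\le\nu_0/2$, then the $H^1$ norm of the solution on the unit ball about $(s,\bp)$ is at most $Ce^{-\nu|\bp|}$, with $C$ independent of $\nu$.

\section{Edge waves of small amplitude}\label{sec small}
Fix $\beta,\theta\in(0,\pi/2)$ and $\alpha\in(0,1/2)$. Let $\TT$ have length $2\pi/k$, identify $(x,y,z)$ with $(s,-t,z)$, and take $\Omega=\Theta_w(\cC)$. For a small $\nu>0$, let $\mathcal X$ and $\mathcal Y$ be the even functions in $C^{2,\alpha}_\nu(\cS)$ and in $C^{0,\alpha}_\nu(\cS)\times C^{1,\alpha}(\TT)$, respectively.

Write $\Phi\circ\Theta_w=s+u$. The first two lines of \eqref{main} become
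\[
 \int_\cC\nabla u\cdot\nabla\zeta=\int_\cC(I-A_w)(e_1+\nabla u)\cdot\nabla\zeta,\qquad A_w:=\det D\Theta_w\,(D\Theta_w^{\mathsf T}D\Theta_w)^{-1}.
\]
The matrix $I-A_w$ is supported in the collar and depends smoothly on $w$. By Lemma \ref{lem flow} with $\eps=1$ and a Neumann series, there is an odd solution for which $\nabla u\in C^{0,\alpha}_\nu$ depends smoothly on small $w\in\mathcal X$.

Let $\cF(c^2,w)$ be the left side of Bernoulli's condition minus $h$, and let $\cB(w)$ be $\theta$ minus the contact angle. Then $(\cF,\cB)$ is a smooth map into $\mathcal Y$ that vanishes at $w=0$. Its zeros solve \eqref{main}.

\subsection{Linearized problem}
By \eqref{JB}, the derivative of $(\cF,\cB)$ at $w=0$ is
\begin{equation}\label{Lc}
 \cL_cw=(-w_{ss}+Jw+c^2u_s,\ Bw),\qquad\text{where}\quad\int_\cC\nabla u\cdot\nabla\zeta=\int_\cS w_s\zeta .
\end{equation}
For $\xi\in L^2(0,\infty)$, let $\cN_k\xi$ be the trace on the meniscus of the solution $\psi\in H^1(\omega)$ of
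\[
 \int_\omega(\nabla\psi\cdot\nabla\zeta+k^2\psi\zeta)=\int_0^\infty\xi\zeta\dd r .
\]
Then
\begin{equation}\label{dual}
 \langle\cN_k\xi,\xi\rangle=\sup_{\psi\ne0}\frac{\big(\int_0^\infty\xi\psi\dd r\big)^2}{\int_\omega(|\nabla\psi|^2+k^2\psi^2)} .
\end{equation}
For $w=\xi(r)\cos ks$, the equation $\cL_cw=0$ reads $\xi=c^2\cT_k\xi$, where
\[
 \cT_k:=k^2(J+k^2)^{-1}\cN_k .
\]
This operator on $H^1(0,\infty)$ is analytic in $k>0$. It is nonnegative and self-adjoint for the inner product given by $Q+k^2\|\cdot\|_{L^2}^2$. Its norm is $c_*(k)^{-2}$, where
\begin{equation}\label{rayleigh}
 c_*(k)^2:=\inf_{\xi\ne0}\frac{Q(\xi)+k^2\|\xi\|_{L^2}^2}{k^2\langle\cN_k\xi,\xi\rangle}.
\end{equation}
The trace inequality gives $\|\cN_k\|\le C/k$ for $k\ge1$, so $c_*(k)\to\infty$ as $k\to\infty$. We compare $c_*$ with the speed of deep-water waves, given by $c_\infty(k)^2:=k+1/k$.

\begin{lemma}[spectrum]\label{lem spectrum}
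The essential spectrum of $\cT_k$ lies in $[0,c_\infty(k)^{-2}]$. If $c_*(k)<c_\infty(k)$, then $c_*(k)^{-2}$ is a simple isolated eigenvalue with a positive eigenfunction $\xi_k$.
\end{lemma}

\begin{proof}
Let $\xi_j\rightharpoonup0$ in $H^1$, let $\psi_j$ be the corresponding potentials, and let $e_j:=\langle\cN_k\xi_j,\xi_j\rangle$ be their energies. The traces of $\psi_j$ tend to zero in $L^2_{\rm loc}$. Far offshore, the meniscus is almost flat and the water is arbitrarily deep. There we apply
\[
 \int_0^m(\psi'^2+k^2\psi^2)\ge k\tanh(km)\,\psi(0)^2
\]
along normal segments of length $m$, with $m$ arbitrarily large. This gives $e_j\ge k\|\cN_k\xi_j\|_{L^2}^2-o(1)$, and hence $e_j\le\|\xi_j\|_{L^2}^2/k+o(1)$. Since $q\to1$ at infinity, we also have $Q(\xi_j)\ge\|\xi_j\|_{L^2}^2-o(1)$. The first assertion follows from Weyl's criterion.

If $c_*<c_\infty$, the infimum in \eqref{rayleigh} is therefore attained. By the strong maximum principle and Hopf's lemma, $\cN_k$ sends nonzero nonnegative functions to positive ones. Replacing a sign-changing $\xi$ by $|\xi|$ thus strictly lowers the quotient. Every minimizer has one sign, so the eigenspace is one-dimensional. A nonnegative minimizer satisfies $(J+k^2)\xi>0$ and $B\xi=0$, and hence is positive.
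\end{proof}

\begin{lemma}[trapping]\label{lem trap}
There is $k_0>0$ such that
\begin{equation}\label{trap}
 c_*(k)<c_\infty(nk)\qquad\text{for all }k>k_0\text{ and all integers }n\ge1 .
\end{equation}
If $\theta=\beta$, then \eqref{stokes} holds and one can take $k_0=\sin\beta$.
\end{lemma}

\begin{proof}
First let $\theta=\beta$. In Cartesian coordinates along and normal to the surface, $\omega=\{-r\tan\theta<\rho<0\}$, and $Q(\xi)=\int(\xi'^2+\xi^2)$. Inserting $\xi=e^{-k\eta r}$ and $\psi=e^{k(\rho-\eta r)}$ into \eqref{dual} and \eqref{rayleigh} gives
\[
 c_*(k)^2\le\frac{(1+k^2+k^2\eta^2)(1+\eta^2/2)}{k\,(1+\eta\cot\theta)} .
\]
Taking $\eta>0$ small, we see that $c_*(k)<c_\infty(k)$ for all $k$. If $k^2\ge1/2$, then $c_\infty(k)\le c_\infty(nk)$ for all $n\ge1$, and \eqref{trap} follows.

Stokes's potential $e^{-kt}$ shows that $\xi=e^{-kr\cos\beta}$ satisfies $\cN_k\xi=\xi/(k\sin\beta)$. This gives the upper bound in \eqref{stokes}. Integration along half-lines parallel to the beach gives
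\[
 \int_\omega(\psi_t^2+k^2\psi^2)\ge k\sin\beta\int_0^\infty\psi^2\dd r,
\]
and hence the lower bound. For $\sin\beta<k<1/\sqrt2$, we conclude that $c_*(k)^2<2=\min c_\infty^2$. This finishes the case $\theta=\beta$.

In general, the dilation $k\omega$ converges locally to the wedge of angle $\theta$ as $k\to\infty$. Using compactly supported approximations of the same test functions, we get
\[
 \limsup_{k\to\infty}\frac{c_*(k)^2}{k}\le\frac{(1+\eta^2)(1+\eta^2/2)}{1+\eta\cot\theta}<1
\]
for small $\eta$. Since $c_\infty(nk)^2>k$, this proves \eqref{trap} for large $k$.
\end{proof}

\begin{lemma}[nonresonance]\label{lem nonres}
There is a set $\mathcal D$ with no accumulation point in $(k_0,\infty)$ such that $I-c_*(k)^2\cT_{nk}$ is invertible for all $n\ge2$ and all $k\in(k_0,\infty)\setminus\mathcal D$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem spectrum} and \ref{lem trap}, the function $c_*$ is analytic on $(k_0,\infty)$, and $I-c_*(k)^2\cT_{nk}$ is an analytic family of Fredholm operators there. Let $k_1$ be the largest point at which $c_*$ attains its minimum over $[k_0+1,\infty)$. For $n\ge2$ we have $c_*(k_1)<c_*(nk_1)$, so the operator is invertible at $k_1$. By Theorem \ref{thm AF}, it is invertible outside a discrete set. On a compact interval of $k$, only finitely many $n$ matter, because $\|\cT_{nk}\|\to0$.
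\end{proof}

\subsection{Proof of local bifurcation}
Fix $k\in(k_0,\infty)\setminus\mathcal D$. Put $c:=c_*(k)$ and $w_*:=\xi_k(r)\cos ks$.

\begin{lemma}[Fredholm property]\label{lem fredholm}
For small $\nu>0$, the operator $\cL_c\colon\mathcal X\to\mathcal Y$ is Fredholm of index $0$, and its null space is spanned by $w_*$.
\end{lemma}

\begin{proof}
On $\mathcal H:=H^1_{\rm even}(\cS)\times H^1_{\rm odd}(\cC)$, the system \eqref{Lc} corresponds to the quadratic form
\[
 \int_\cS w_s^2+\int_\TT Q(w)\dd s-2c^2\int_\cS uw_s+c^2\int_\cC|\nabla u|^2 .
\]
Eliminate $u$ and expand $w$ in a cosine series. We obtain the direct sum of $J$ and the operators $(J+n^2k^2)(I-c^2\cT_{nk})$, $n\ge1$. By \eqref{Q}, the three preceding lemmas, and the fact that $\|\cT_{nk}\|\to0$, the form is Fredholm. Its kernel is spanned by $w_*$ together with its potential.

Choose an even function $e\in C_c^\infty(\cS)$ with $\langle e,w_*\rangle\ne0$, and add $\langle w,e\rangle^2$ to the form. For an element of the new kernel, testing with $w_*$ and its potential gives $\langle w,e\rangle=0$. It then lies in the old kernel, and so it vanishes. Hence the new form is an isomorphism.

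Conjugation by $e^{\varphi(\bp)}$ changes the form by $O(\|\nabla\varphi\|_\infty)$. By Lemma \ref{lem CT}, data in $\mathcal Y$ give a solution $(w,u)$ whose local $H^1$ norms are $O(e^{-\nu|\bp|})$. We improve this by local estimates, each of which preserves the weight.
\begin{enumerate}[label=\roman*)]
\item The trace of $u$ is in $L^4$, so the Robin problem for $w$ gives $w\in W^{1,4}$.
\item The Neumann datum of $u$ is then in $L^4$. The De Giorgi--Nash estimate on Lipschitz domains gives $u\in C^{\alpha'}$ for some $\alpha'\in(0,\alpha]$, and hence $w\in C^{1,\alpha'}$.
\item For $\zeta$ supported in the collar, $\int_\cS w_s\zeta=\iiint w_s\zeta_\varrho\dd s\dd r\dd\varrho$. So Lemma \ref{lem edge} gives $u\in C^{1,\alpha'}$, and hence $w\in C^{2,\alpha'}$.
\item Repeating the last step gives $u\in C^{1,\alpha}$ and $w\in C^{2,\alpha}$.
\end{enumerate}
Thus $w\mapsto\cL_cw+(\langle w,e\rangle e,0)$ is an isomorphism from $\mathcal X$ onto $\mathcal Y$. The solution with datum $(e,0)$ is $w_*/\langle w_*,e\rangle$, so $w_*\in\mathcal X$. Both assertions follow.
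\end{proof}

\begin{proof}[Proof of Theorem \ref{thm small}]
If $\cL_cw=(F,0)$, then $\langle F,w_*\rangle=0$ by symmetry. The derivative of $\cL_cw_*$ with respect to $c^2$ is $(-k^2(\cN_k\xi_k)\cos ks,\,0)$. Since $\langle\cN_k\xi_k,\xi_k\rangle>0$, it is not in the range of $\cL_c$. By Lemma \ref{lem fredholm}, Theorem \ref{thm CR} applies and gives a curve of zeros with $w=aw_*+O(a^2)$. For small $a\ne0$ these depend on $s$, and they decay because $\nu>0$. Part b) is contained in Lemma \ref{lem trap}.
\end{proof}

\section{Edge waves of large amplitude}\label{sec large}
We now assume the hypotheses of Theorem \ref{thm large}, define $\beta$ and $c$ by \eqref{scaling}, and let $\TT$ have length $L/\eps$. Set
\[
 Z:=\sin\vartheta_0,\qquad(\Pi w)(s):=\int_0^\infty w(s,r)Z(r)\dd r .
\]
The function $Z$ and its derivatives are $O(e^{-r})$. Since $\vartheta_0'=-2\sin(\vartheta_0/2)$,
\begin{equation}\label{moments}
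 \int_0^\infty Z\dd r=h_0,\qquad\int_0^\infty Z^2\dd r=\int_0^\theta\frac{\sin^2\vartheta}{2\sin(\vartheta/2)}\dd\vartheta=h_0\ell .
\end{equation}
By \eqref{Q}, the form $Q_0$ is nonnegative and vanishes only on multiples of $Z$. It is a compact perturbation of the square of the $H^1$ norm. Therefore
\begin{equation}\label{coercive}
 Q_0(\xi)+\langle\xi,Z\rangle^2\ge C^{-1}\|\xi\|_{H^1}^2 .
\end{equation}

\subsection{Approximate solutions}
Fix a smooth diffeomorphism $P(S,T)$ from $\R\times[-2T_0,\infty)$ onto a neighborhood of $\overline D$. We require it to respect the periodicity and the reflection, and to satisfy
\[
 P=\gamma(S)-Tn(S)\quad\text{for }|T|\le2T_0,\qquad P=(2\pi S/L,-T)\quad\text{for }T\ge T_1 .
\]
Such a map is obtained from the conformal parametrization of $D$ by modifying it in a collar of $\Gamma$ and near infinity. Let $\chi_1$ be a cutoff equal to $1$ on $[-T_0,T_0]$ and supported in $(-2T_0,2T_0)$. If $f$ is small in $C^2$, then
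\[
 P_f:=P+\chi_1(T)\big[(\gamma_f-Tn_f)-(\gamma-Tn)\big]
\]
is again a diffeomorphism, and it maps $\{T>0\}$ onto $D_f$.

The constants are chosen in the following order. The matrices to which we apply Lemma \ref{lem flow} will have ellipticity constants depending only on $P$. We take $\mu:=\mu_0$ and $\delta$ from that lemma. Next we fix $\alpha>0$ with
\[
 3\alpha\le\delta,\qquad(1+2\alpha)\theta<\pi .
\]
A large number $K$ will be chosen later, and $\eps$ is small depending on $K$. Constants $C$ are independent of $\eps$ and $K$, while $C_K$ may depend on $K$. The notation $u=O(\varpi)$ means that the $C^\alpha$ norm of $u$ on the unit ball about each point is at most $C$ times the value of $\varpi$ there. The balls are taken in the variables $s,t,z,r$. We write $O_K$ when the constant is $C_K$.

The unknown $w$ ranges over the convex set
\[
 \cK:=\big\{w\text{ even}:\ \|w\|_{2,\mu\eps}\le K\eps,\ \ \|\Pi w\|_{C^{2,\alpha}(\TT)}\le\eps^{1+2\alpha}\big\}.
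\]
Each $w\in\cK$ determines a planar curve, as follows. The function $b(S):=\eps^{-1}(\Pi w)(S/\eps)$ satisfies $\|b\|_{C^\alpha}\le C\eps^\alpha$. The map $\cE$ is smooth near $0$ from even $C^{2,\alpha}$ functions to even $C^\alpha$ functions. Its derivative at $0$ is $-\partial_S^2$ plus an operator bounded into $C^{1,\alpha}$, so it is Fredholm of index $0$. Its kernel consists of smooth functions, and is thus trivial by hypothesis. By the inverse function theorem there is a unique small $f$ with
\begin{equation}\label{forced}
 \cE(f)=b,\qquad\|f\|_{C^{2,\alpha}}\le C\eps^\alpha .
\end{equation}
In other words, $\Pi w$ acts on the planar wave as an applied pressure. We define $\Omega$ to be the image of $\Theta_w(\cC)$ under
\begin{equation}\label{physical}
 (s,t,z)\mapsto\big(\eps^{-1}P_f(\eps s,\eps t),\ z\big).
\end{equation}

Extend $\phi_f$ across $\Gamma_f$ as an odd function with uniform local $C^{2,\alpha}$ bounds, and define
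\[
 p(S,T):=G(Y+T)+\frac\lambda2\big(|\nabla\phi_f(X,Y)|^2-1\big),\qquad(X,Y)=P_f(S,T).
\]
This function and its gradient are bounded by $Ce^{-T}$. Its trace $p_0:=p(\cdot,0)$ is bounded in $C^{1,\alpha}$. Equation \eqref{forced} says that
\begin{equation}\label{kappa}
 \eps\kappa_f(\eps s)=(\Pi w)(s)-\eps p_0(\eps s).
\end{equation}
It follows that $\partial_s[\kappa_f(\eps s)]=O(\eps^{2\alpha})$. Since $f''$ is a smooth function of $(S,f,f',\kappa_f)$, we also have $f\in C^{3,\alpha}$ and $\partial_s[f''(\eps s)]=O(\eps^{2\alpha})$. In particular, the map \eqref{physical} is $C^{2,\alpha}$.

This map pulls the Euclidean metric back to $g+\mathrm dz^2$, where $g(s,t)=(DP_f^{\mathsf T}DP_f)(\eps s,\eps t)$. In the \emph{near zone} $|\eps t|\le T_0$,
\begin{equation}\label{fermi}
 g=j^2(1-\eps t\kappa_f)^2\,\mathrm ds^2+\mathrm dt^2,\qquad j:=|\gamma_f'(\eps s)| .
\end{equation}
In the \emph{far zone} $\eps t\ge T_1$, we have $g=(2\pi/L)^2\mathrm ds^2+\mathrm dt^2$. Everywhere, $g$ is uniformly elliptic and
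\begin{equation}\label{dg}
 \nabla g=O(\varsigma(t)),\qquad\varsigma(t):=\min\big\{\eps(1+|t|),\ \eps^{2\alpha}\big\}.
\end{equation}

\subsection{The flow and the surface conditions}
We pull $\Phi$ back to $\cC$ and compare it with the planar potential
\[
 \Phi_0(s,t,z):=\eps^{-1}\phi_f\big(P_f(\eps s,\eps t)\big).
\]

\begin{lemma}[the flow is almost planar]\label{lem planar}
For each $w\in\cK$, the first two lines of \eqref{main} have a unique solution of the form $\Phi_0+u$ with $u\in H^1(\cC)$ odd. It satisfies
\[
 \|\nabla u\|_{0,\mu\eps}\le C_K\eps^\delta .
\]
\end{lemma}

\begin{proof}
The pulled-back problem is $\int_\cC A\nabla(\Phi_0+u)\cdot\nabla\zeta=0$, for $\zeta$ of bounded support. Here $A$ differs from
\[
 A_0:=\sqrt{\det g}\ \operatorname{diag}(g^{-1},1)
\]
by a matrix that is supported in the collar and is $O_K(\eps e^{-\mu\eps r})$. The angle of $\cC$ in the metric $A^{-1}$ is the physical contact angle, which is within $C_K\eps$ of $\theta$. By \eqref{gain}, it suffices to write
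\begin{equation}\label{goal}
 \int_\cC A\nabla\Phi_0\cdot\nabla\zeta=\int_\cC F\cdot\nabla\zeta,\qquad\|F\|_{0,\mu\eps}\le C_K\eps,
\end{equation}
where $F$ has the symmetry and support required in Lemma \ref{lem flow}. The field $(A-A_0)\nabla\Phi_0$ is already of this kind.

Let $\psi_f$ be the stream function of $\phi_f$ that vanishes on $\Gamma_f$, extended across $\Gamma_f$ as an even $C^{2,\alpha}$ function. Put $\Psi:=\psi_f\circ P_f$. With the appropriate sign of $\psi_f$,
\[
 A_0\nabla\Phi_0=\mathbf J:=(\Psi_T,-\Psi_S,0)(\eps s,\eps t)\qquad\text{for }t\ge0 .
\]
The set $\omega\cap\{t<0\}$ is uniformly bounded, and there $A_0\nabla\Phi_0-\mathbf J=O(\eps)$. This difference can also be put into $F$. Since $\mathbf J$ is divergence free and tangent to the beach,
\[
 \int_\cC\mathbf J\cdot\nabla\zeta=\int_\cS\rho\,\zeta\dd s\dd r,\qquad\rho:=\Psi_S(\eps s,\eps t(r))\sin\vartheta(r).
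\]
We have $\Psi_S=O(e^{-\eps r/2})$, and also $\Psi_S=O(\eps(1+r))$ because $\Psi(S,0)=0$. Hence $\rho=\rho_1+\rho_2$, where the odd functions
\[
 \rho_1:=\Psi_SZ\quad\text{and}\quad\rho_2:=\Psi_S(\sin\vartheta-Z)
\]
are $O(\eps e^{-r/2})$ and $O(\eps^2e^{-\eps r/2})$, respectively. Define
\[
 a_2(s,r):=-\int_0^re^{-\eps(r-r')/2}\rho_1(s,r')\dd r',\qquad a_1(s,r):=-\int_0^s\Big(\rho_2-\frac\eps2a_2\Big)(s',r)\dd s' .
\]
The function $a_1$ is periodic because its integrand is odd. Both functions are $O(\eps e^{-\eps r/2})$. Moreover, $a_2(s,0)=0$ and $\rho=-\partial_sa_1-\partial_ra_2$. In the collar coordinates,
\[
 \int_\cS\rho\,\zeta=\iiint\rho\,\partial_\varrho(\chi\zeta)\dd s\dd r\dd\varrho
 =\iiint\big[\chi'(a_1\zeta_s+a_2\zeta_r)+\chi\rho\,\zeta_\varrho\big]\dd s\dd r\dd\varrho .
\]
Since $\mu\le1/2$, this proves \eqref{goal}.
\end{proof}

With this potential, let $\cF(w)$ be the left side of Bernoulli's condition minus $h$, and let $\cB(w)$ be $\theta$ minus the contact angle. Write $g^{il}$ for the entries of the inverse of $g(s,t(r))$. With $(\partial_1,\partial_2)=(\partial_s,\partial_r)$ and summation over repeated indices, set
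\begin{align*}
 \cL v&:=-\partial_i(g^{il}\partial_lv)+q_0v+Z\,\Pi v,\\
 E&:=\ell\,p(\eps s,\eps t(r))-p_0(\eps s)Z(r).
\end{align*}
Both $\cL$ and $E$ depend on $w$ only through $f$. We have $p(\eps s,\eps t(r))=p_0(\eps s)+O(\eps(1+r))$, so \eqref{moments} gives
\begin{equation}\label{E}
 \|E\|_{0,\mu\eps}\le C,\qquad\|\Pi E\|_{C^\alpha}\le C\eps .
\end{equation}
The cancellation in $\Pi E$ is what determines the constant $\ell$.

\begin{lemma}[expansion]\label{lem expansion}
For $w\in\cK$, we have $\cF(w)=\cL w+\eps E+\cR$ and $\cB(w)=B_0w+\cR_0$, where
\[
 \|\cR\|_{0,\mu\eps}\le C_K\eps^{1+2\alpha},\qquad\|\Pi\cR\|_{C^\alpha}\le C_K\eps^{1+\delta},\qquad\|\cR_0\|_{C^{1,\alpha}}\le C_K\eps^2 .
\]
\end{lemma}

\begin{proof}
We keep $f$ fixed and compute in the metric $g+\mathrm dz^2$. Let $H[v]$ be the curvature of the surface $(s,\mm+v\bv)$.

\emph{The undisplaced surface.} In the near zone, \eqref{fermi} gives
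\[
 H[0]=-\vartheta'+\frac{\eps\kappa_f\sin\vartheta}{1-\eps t\kappa_f}.
\]
In the far zone, $H[0]=-\vartheta'$. Between the two zones, $\vartheta$ and $\vartheta'$ are $O(\eps^2)$, and so is $H[0]$. The weight $e^{\mu\eps r}$ is bounded outside the far zone. Since $\sin\vartheta=Z+O(\eps^2)$ and $tZ$ is bounded, it follows that on all of $\cS$
\begin{equation}\label{H0}
 H[0]=-\vartheta'+\eps\kappa_fZ+O(\eps^2e^{-\mu\eps r}).
\end{equation}

\emph{The displacement.} The curvature $H[w]$ is a smooth function of $r$, $\beta$, $w$, $\nabla w$, $\nabla^2w$, and finitely many coefficients that are bounded in $C^\alpha$. Indeed, off the support of $\chi_0$ the displacement does not change $t$, and the coefficients are $g$ and $\nabla g$ at $(s,t(r))$. On the support of $\chi_0$, by \eqref{fermi}, they are $j$ and the quantities $\partial_sj$, $\eps\kappa_f$, $\eps\partial_s\kappa_f$, which are $O(\eps)$. Thus $H[w]-H[0]$ equals its linear part up to $O_K(\eps^2e^{-\mu\eps r})$.

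In the linear part, we set $\beta=0$ and freeze $g$ at the point considered. By \eqref{dg}, this changes the coefficients by $O(\varsigma(r))$. In the near zone the result is the Jacobi operator of a cylinder, $-g^{11}\partial_s^2-\partial_r^2-\vartheta_0'^2$. Outside the near zone, $\vartheta_0$ is exponentially small in $1/\eps$, and the result is $-g^{il}\partial_i\partial_l$ up to coefficients of that size. Using \eqref{dg} again,
\begin{equation}\label{Hw}
 H[w]-H[0]=-\partial_i(g^{il}\partial_lw)-\vartheta_0'^2w+O_K\big(\eps\,\varsigma(r)e^{-\mu\eps r}\big).
\end{equation}

\emph{Height and speed.} Write $V=(z\cos\beta-t\sin\beta)+(y+t)\sin\beta$. By \eqref{rest}, the first term equals $h+\vartheta'+w\cos(\vartheta-\beta)$ on the displaced surface. By \eqref{scaling}, the second equals $\eps\ell G(Y+T)$. By Lemma \ref{lem planar}, $|\nabla\Phi|^2$ differs from $|\nabla\phi_f|^2$, evaluated at $P_f(\eps s,\eps t(r))$, by $O_K(\eps^\delta e^{-\mu\eps r})$. Since $c^2=\eps\ell\lambda$,
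\begin{equation}\label{Vw}
 V-h+\frac{c^2}2\big(|\nabla\Phi|^2-1\big)=\vartheta'+w\cos\vartheta_0+\eps\ell\,p(\eps s,\eps t(r))+O_K(\eps^{1+\delta}e^{-\mu\eps r}).
\end{equation}
Add \eqref{H0}, \eqref{Hw}, and \eqref{Vw}, and substitute \eqref{kappa}. This gives the formula for $\cF$, with
\[
 \cR=O_K\big(\eps\,(\eps^\delta+\varsigma(r))\,e^{-\mu\eps r}\big).
\]
The two bounds for $\cR$ follow from $\varsigma\le\eps^{2\alpha}$ and $\int_0^\infty\varsigma Z\dd r\le C\eps$.

\emph{The contact angle.} By \eqref{fermi}, the angle is a smooth function of $\beta$, $w$, $w_r$, and $g^{11}w_s^2$ at $r=0$, where $g^{11}$ is now taken at the displaced point. Since $g$ is bounded in $C^{1,\alpha}$, we get $\|\cB(w)-Bw\|_{C^{1,\alpha}}\le C_K\eps^2$. Finally, the coefficients of $B$ and $B_0$ differ by $O(\eps^2)$.
\end{proof}

\subsection{Linearized problem}
The term $Z\Pi$ makes $\cL$ invertible uniformly in $\eps$.

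\begin{lemma}[uniform invertibility]\label{lem inverse}
For $F\in C^{0,\alpha}_{\mu\eps}(\cS)$ and $F_0\in C^{1,\alpha}(\TT)$, the problem $\cL v=F$, $B_0v=F_0$ has a unique solution in $C^{2,\alpha}_{\mu\eps}(\cS)$. It is even if the data are even, and
\begin{align}
 \|v\|_{2,\mu\eps}&\le C\big(\|F\|_{0,\mu\eps}+\|F_0\|_{C^{1,\alpha}}\big),\label{inv1}\\
 \|\Pi v\|_{C^{2,\alpha}}&\le C\big(\|\Pi F\|_{C^\alpha}+\|F_0\|_{C^\alpha}+\eps\|v\|_{2,\mu\eps}\big).\label{inv2}
\end{align}
\end{lemma}

\begin{proof}
The weak formulation is $\mathfrak a(v,\zeta)=\int_\cS F\zeta+\int_\TT F_0\,\zeta(s,0)\dd s$, where
\[
 \mathfrak a(v,v)=\int_\cS\big(g^{il}\partial_iv\,\partial_lv+q_0v^2\big)+\int_\TT\big((\Pi v)^2-h_0\cot\theta\,v(s,0)^2\big)\dd s .
\]
Choose smooth functions $\eta_1(r)$ and $\eta_2(r)$ with $\eta_1^2+\eta_2^2=1$ and $|\eta_i'|\le C\eps$. We take $\eta_1$ supported in the near zone and equal to $1$ for $\eps r\le T_0/2$. Then
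\[
 \mathfrak a(v,v)\ge\mathfrak a(\eta_1v,\eta_1v)+\mathfrak a(\eta_2v,\eta_2v)-C\eps\|v\|_{H^1}^2 .
\]
In the near zone, $g^{22}=1$ and $g^{12}=0$, so the first term is coercive by \eqref{coercive}. The second is coercive because $q_0\ge1/2$ on the support of $\eta_2$. Thus $\mathfrak a$ is coercive on $H^1(\cS)$, uniformly in $\eps$. This gives existence, uniqueness, and the assertion about parity.

Conjugation by $e^\varphi$ changes $\mathfrak a$ by at most $C\|\nabla\varphi\|_\infty$ when this norm is small. For the nonlocal term, this holds because $Z=O(e^{-r})$. Lemma \ref{lem CT} then bounds the weighted local $H^1$ norms of $v$ by the right side of \eqref{inv1}. Consequently $\Pi v$ obeys the same bound in $H^1$ of each unit interval, and hence in $C^\alpha$. Moving $Z\Pi v$ to the right side, we obtain \eqref{inv1} from the local Schauder estimates for the Robin problem.

Now apply $\Pi$ to the equation. The coefficients of $\partial_i(g^{il}\partial_l\,\cdot)$ differ from those of $j^{-2}\partial_s^2+\partial_r^2$ by $O(\eps(1+r))$. Also, $\Pi(-v_{rr}+q_0v)=-Z(0)B_0v$ by two integrations by parts. Therefore
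\[
 -j^{-2}(\Pi v)''+h_0\ell\,\Pi v=\Pi F+F_0\sin\theta+O(\eps\|v\|_{2,\mu\eps}).
\]
Since $h_0\ell>0$, the maximum principle and the equation itself give \eqref{inv2}.
\end{proof}

\subsection{Proof of existence}
\begin{proof}[Proof of Theorem \ref{thm large}]
For $w\in\cK$, let $v$ solve $\cL v=\cF(w)$, $B_0v=\cB(w)$, and define $\mathcal M(w):=w-v$. A fixed point of $\mathcal M$ satisfies $\cF(w)=0$ and $\cB(w)=0$.

By Lemma \ref{lem expansion}, the function $\tilde w:=\mathcal M(w)$ solves
\[
 \cL\tilde w=-\eps E-\cR,\qquad B_0\tilde w=-\cR_0 .
\]
Hence \eqref{E} and Lemma \ref{lem inverse} give
\[
 \|\tilde w\|_{2,\mu\eps}\le C_0\eps+C_K\eps^{1+2\alpha},\qquad\|\Pi\tilde w\|_{C^{2,\alpha}}\le C_K\eps^{1+\delta},
\]
where $C_0$ does not depend on $K$. Take $K:=2C_0$. Since $\delta\ge3\alpha$, the map $\mathcal M$ sends $\cK$ into itself for small $\eps$.

Fix such an $\eps$. The set $\cK$ is compact in the space of bounded $C^2$ functions on $\cS$. To see that $\mathcal M$ is continuous in this topology, let $w_m\to w$ in $\cK$. The corresponding $f_m$ are bounded in $C^{3,\alpha}$, so they converge to $f$ in $C^3$ by the uniqueness in \eqref{forced}. By the bound and the uniqueness in Lemma \ref{lem planar}, the potentials converge locally in $C^1$. Thus $\cF(w_m)$, $\cB(w_m)$, and the coefficients of $\cL$ converge locally uniformly. By the uniqueness in Lemma \ref{lem inverse}, the only limit point of $\mathcal M(w_m)$ is $\mathcal M(w)$.

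Schauder's theorem now provides a fixed point $w$, and with it a solution of \eqref{main}. The surface is embedded and $C^{2,\alpha}$, because $\Theta_w$ and \eqref{physical} are diffeomorphisms of that class. The potential is $C^{1,\alpha}$ by Lemma \ref{lem planar}. The decay offshore follows from the weighted bounds on $w$ and $\nabla u$.

The rescaled shoreline is
\[
 S\mapsto\gamma_f(S)+\frac{\eps\,w(S/\eps,0)}{\sin\theta}\,n_f(S).
\]
By \eqref{forced}, it is within $C\eps^\alpha$ of $\gamma$ in $C^1$. This proves a), and shows that the solution depends on $x$. Part b) follows from Lemma \ref{lem planar} and \eqref{forced}. For c), note that $z(r)=h_0+O(e^{-r}+\beta r)$, and that $r$ is comparable to $1/\eps$ above a compact subset of $D$.
\end{proof}

\subsection{Crapper shorelines}
It remains to find nondegenerate planar waves near $\Gamma_a$. The next lemma is essentially contained in \cite{OS,AAW,deBoeck}. We prove it in the form that we need.

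\begin{lemma}[nondegeneracy]\label{lem crapper}
Let $0<a<a_*$, and let $\lambda$ be given by \eqref{crapper}. For all small $G>0$ there is a nondegenerate planar wave with parameters $G$ and $\lambda$. As $G\to0$, these waves converge in $C^2$ to a vertical translate of $\Gamma_a$.
\end{lemma}

\begin{proof}
For any curve as in Section 1.2, let $W$ map the lower half-plane conformally and symmetrically onto $D$, with $W(\xi)-\xi$ bounded and periodic. Put $u:=-\log|W'|$ on the real axis, and let $\Lambda$ be the Fourier multiplier with symbol $|m|$. Then $|\nabla\phi|=e^u$ and $\kappa=-e^u\Lambda u$, so
\begin{equation}\label{conformal}
 \cE=e^u(\lambda\sinh u-\Lambda u)+GY .
\end{equation}
Over one period, $\int\kappa\dd X=0$ and $\int|\nabla\phi|^2\dd X=\operatorname{Re}\int\mathrm d\xi/W'=2\pi$. Thus every such curve satisfies
\begin{equation}\label{identity}
 \int\cE\dd X=G\int Y\dd X .
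\end{equation}

Translate $\Gamma_a$ so that $\int Y\dd X=0$, and use it as the reference curve. We first show that, when $G=0$, the kernel of $\cE'(0)$ consists of vertical translations. An element $f$ of the kernel is smooth. It is the normal component of a symmetric variation $\dot W=W'\Xi$, where $\Xi$ is bounded, periodic, and holomorphic, and $\operatorname{Im}\Xi=f/|W'|$ on the real axis. The corresponding variation $v=-\operatorname{Re}(\dot W'/W')$ of $u$ is even and has mean zero. By \eqref{conformal} and \eqref{crapper},
\[
 \Lambda v=\lambda\cosh(u)\,v=\Big(\frac{2(1-a^4)}{1+a^4-2a^2\cos2\xi}-\lambda\Big)v .
\]
Let $v_m$ be the Fourier coefficients of $v$, and put $y_m:=(|m|+\lambda)v_m$. Then
\[
 a^2(y_{m+2}+y_{m-2})=\Big(1+a^4-\frac{2(1-a^4)}{|m|+\lambda}\Big)y_m,\qquad m\in\mathbb Z .
\]
Since $y_0=0$ and $y_2=y_{-2}$, all terms of even index vanish. On the odd integers, the Wronskian of two solutions is constant, so any two decaying solutions are proportional. Translation invariance provides one such solution, coming from
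\[
 u'=-4\sum_{m\ge1,\ m\text{ odd}}a^m\sin m\xi .
\]
This function is odd while $v$ is even, so $v=0$. Hence $\dot W$ is constant, and it is imaginary by symmetry.

Now consider, for $d\in\R$, the map
\[
 (f,d,G)\mapsto\Big(\cE(f)-d,\ \int_{\Gamma_f}Y\dd X\Big).
\]
Its derivative with respect to $(f,d)$ at the origin is Fredholm of index $0$. For $(f,d)$ in its kernel, differentiating \eqref{identity} gives $d=0$. Then $f$ is a vertical translation, and the second component forces $f=0$. So the derivative is invertible, and the implicit function theorem gives zeros $(f_G,d_G)$ for small $G$. By \eqref{identity}, $d_G=0$. The resulting curves solve \eqref{planar}, and they are smooth by elliptic regularity.

Finally, let $G>0$ be small and suppose that $\cE'(f_G)\dot f=0$. Differentiating \eqref{identity} shows that $\dot f$ preserves $\int Y\dd X$ to first order. Thus $(\dot f,0)$ is in the kernel of the derivative above, taken at $(f_G,0,G)$. That derivative is still invertible, so $\dot f=0$. At a zero of $\cE$, injectivity of the linearization does not depend on the reference curve. Hence the wave is nondegenerate.
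\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose $G>0$ so small that the wave of Lemma \ref{lem crapper} is non-flat and within $\eta/2$ of a translate of $\Gamma_a$. Then apply Theorem \ref{thm large}, noting that every small $\beta$ arises from some $\eps$ in \eqref{scaling}. The maximum of $\arg W_a'$ is $4\arctan a$, which exceeds $\pi/2$ when $a>\sqrt2-1$. In that case the horizontal component of the tangent changes sign, and this persists under small $C^1$ perturbations.
\end{proof}

\appendix
\section{Two results from functional analysis}

\begin{thm}[Crandall and Rabinowitz \cite{CR}]\label{thm CR}
Let $\mathcal X$ and $\mathcal Y$ be Banach spaces. Let $\mathcal G$ be a smooth map from a neighborhood of $(\tau_*,0)$ in $\R\times\mathcal X$ into $\mathcal Y$, with $\mathcal G(\tau,0)=0$. Assume that $\mathcal G_w(\tau_*,0)$ is Fredholm of index $0$, that its kernel is spanned by $w_*\ne0$, and that its range does not contain $\mathcal G_{\tau w}(\tau_*,0)w_*$. Then near $(\tau_*,0)$ the zero set of $\mathcal G$ consists of the line $w=0$ and a $C^1$ curve $(\tau(a),w(a))$, with $\tau(0)=\tau_*$ and $w(a)=aw_*+O(a^2)$.
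\end{thm}

\begin{thm}[Analytic Fredholm theorem {\cite[Section XI.8]{GGK}}]\label{thm AF}
Suppose that a real-analytic family of Fredholm operators on an open interval is invertible at one point. Then the points at which it is not invertible do not accumulate in the interval.
\end{thm}

\end{document}
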